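\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\sO}{\mathcal O}
\newcommand{\fg}{\mathfrak g}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\ct}{\mathbin{\lrcorner}}
\newcommand{\rt}{\operatorname{td}_X^{1/2}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\RR}{RR}

\theoremstyle{plain}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Prop}[subsection]{Proposition}
\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{Rem}[subsection]{Remark}
\numberwithin{equation}{section}

\title[Projective spaces and hyperk\"ahler cohomology]{Projective spaces and the cohomology ring of a hyperk\"ahler manifold}
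\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be any hyperk\"ahler manifold of dimension $2n$. We show that its rational cohomology ring maps canonically onto the symmetric algebra of $H^2(X,\Q)$, truncated at the middle degree. It follows that $\P^n$ maps continuously to $X$ with any prescribed line class, up to a multiple, and that the Riemann--Roch polynomial of $X$ is an integral over $\P^n$. No fibration and no condition on $b_2(X)$ is needed.
\end{abstract}

\maketitle

\section{Introduction}

Projective $n$-space occurs in two ways in the geometry of a hyperk\"ahler manifold $X$ of dimension $2n$. First, it is the base of every Lagrangian fibration. For smooth bases this is due to Hwang~\cite{Hwang} and, without projectivity of $X$, to Greb and Lehn~\cite{GL}. Smoothness of the base is proved in the recent preprint~\cite{OAI}; see also~\cite{Kim}. Second, it may occur as a Lagrangian submanifold, for instance as a section of such a fibration.

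Both situations are special. The solution of the SYZ conjecture \cite{OAISYZ,EM} yields a fibration on some deformation of $X$ if $b_2(X)\geq5$, but this inequality is not known in general, and a fibration need not have a section. We show that the cohomology ring of \emph{every} hyperk\"ahler manifold behaves as if $X$ contained a $\P^n$ in each direction of $H_2(X,\Q)$.

\begin{Thm}\label{thm main}
Let $X$ be a hyperk\"ahler manifold of dimension $2n$, and put $V=H^2(X,\Q)$. There is a canonical homomorphism of graded $\Q$-algebras
\[
\rho\colon H^*(X,\Q)\longrightarrow \Sym^*V/\Sym^{>n}V
\]
which is the identity on $V$. It is a morphism of Hodge structures and commutes with parallel transport.
\end{Thm}

Verbitsky~\cite{Ver} proved that $\Sym^kV\to H^{2k}(X,\Q)$ is injective for $k\leq n$. Theorem~\ref{thm main} says that these injections split \emph{multiplicatively}. For example, no non-zero element of $\Sym^kV$ with $k\le n$ is a sum of products of classes of odd degree.

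We use the Beauville--Bogomolov form $q$ to view $\Sym^*V$ as the ring of polynomial functions on $V$. Evaluating $\rho$ at $\beta\in V_\C$ gives a graded ring homomorphism
\[
\rho_\beta\colon H^*(X,\C)\longrightarrow H^*(\P^n,\C)=\C[u]/(u^{n+1}),
\qquad \rho_\beta(\alpha)=q(\alpha,\beta)\,u\quad(\alpha\in V_\C).
\]
The next result describes it explicitly. The positive rational numbers $c_X$ and $r_X$ are defined by~\eqref{eq NW} below, and $\RR_X$ is the polynomial with $\chi(L)=\RR_X(q(L))$ for all line bundles $L$ on deformations of $X$.

\begin{Thm}\label{thm RR}
Let $\beta\in V_\C$ satisfy $q(\beta)=-2r_X$, and let $\lambda(\beta)$ be the component of $\exp(\beta)\rt$ in $H^{2n}(X,\C)$. Then
\begin{align}
\int_X a\,\lambda(\beta)&=c_X\int_{\P^n}\rho_\beta(a)\qquad\text{for all }a\in H^*(X,\C),\label{eq class}\\
\RR_X(x)&=c_X\int_{\P^n}\exp\bigl((\tfrac x2+2r_X)u\bigr)\,\rho_\beta\bigl(\rt\bigr).\label{eq RR}
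\end{align}
The roots of $\RR_X$ form an arithmetic progression with difference $2\delta$ if and only if $\rho_\beta(c(X))=(1-\delta^2u^2)^{n+1}$.
\end{Thm}

For all known deformation types the last condition holds with $\delta=1$, by the formulae collected and completed in~\cite{Rios}. Thus $\rho_\beta(c(X))$ is then exactly what one obtains by restricting to a Lagrangian $\P^n$. In general, the theorem gives this geometric meaning to the arithmetic progression conjectured by Beckmann and Song~\cite{BS}.

\begin{Cor}\label{cor top}
Let $X$ be a hyperk\"ahler manifold of dimension $2n$.
\begin{enumerate}
\item There is an integer $m>0$ such that, for every CW complex $Y$ of dimension at most $2n+1$ and every homomorphism $\psi\colon H^2(X,\Z)\to H^2(Y,\Z)$, the homomorphism $m\psi$ is induced by a continuous map $Y\to X$.
\item A continuous map $\P^k\to X$ that is non-zero on $H^2$ exists if and only if $1\le k\leq n$.
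\item For every Lagrangian fibration $f\colon X\to\P^n$ there is a continuous map $s\colon\P^n\to X$ such that $f\circ s$ has positive degree. In particular, $f$ has a section in the rational homotopy category.
\end{enumerate}
\end{Cor}

These results are cohomological and topological. They do not produce holomorphic planes or fibrations, and they fall short of the finiteness and classification problems for hyperk\"ahler manifolds.

The closest earlier work is the following. Markman~\cite{Mar} and Beckmann~\cite{Beck} studied the action of the \emph{second} Hochschild cohomology group on Mukai vectors. The invariance of $\rt$ in Lemma~\ref{lem orbit} is their result that $\sO_X$ is atomic. The expression $\lambda(\beta)$ was proposed by Song for the class of a Lagrangian plane in a manifold of $K3^{[n]}$-type; see Oberdieck~\cite{Ob}. For Chern classes, the multiplicativity of $\rho$ and formula~\eqref{eq RR} have diagrammatic counterparts in the wheeling calculus of \cite{BLT,BL}, whose use in hyperk\"ahler geometry goes back to \cite{HS,NW}; see also~\cite{Jiang}. Theorem~\ref{thm main} concerns all cohomology classes, including those that are not given by diagrams.

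The proof starts by deforming $X$ to a projective manifold. There the \emph{whole} Hochschild cohomology ring acts on $\rt$ through $H^*(X,\sO_X)$, which is the cohomology ring of $\P^n$. A symplectic star operator turns this action into cup product and gives one homomorphism $\rho_\beta$. We then move $\beta$ by the Looijenga--Lunts--Verbitsky algebra and show that $\rho_\beta$ depends polynomially on $\beta$, with the right degree.

\section{Preliminaries}\label{sec prelim}

\begin{definition}
A \emph{hyperk\"ahler manifold} is a simply connected compact K\"ahler manifold $X$ whose holomorphic two-forms are the multiples of one symplectic form $\sigma$. We scale $\sigma$ so that $q(\sigma,\bar\sigma)=1$. The \emph{extended lattice} is
\[
\widetilde V=\Q e_-\oplus V\oplus\Q e_+ ,
\]
where $e_\pm$ are isotropic, orthogonal to $V$, and $q(e_-,e_+)=-1$. We write $HT^*(X)=\bigoplus H^j(X,\bigwedge^iT_X)$. This algebra acts on $H^*(X,\C)=\bigoplus H^j(X,\Omega_X^i)$ by contraction, denoted $\ct$.
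\end{definition}

Recall that $b_2(X)\ge3$, that $H^*(X,\sO_X)=\C[\bar\sigma]/(\bar\sigma^{n+1})$, and that the odd Chern classes vanish rationally. Moreover, $X$ has projective deformations, and $\alpha^{n+1}=0$ for every isotropic $\alpha\in V_\C$; see~\cite{GHJ}. The other facts we use are gathered in the next statement.

\begin{Prop}\label{prop known}
Let $X$ be a hyperk\"ahler manifold of dimension $2n$.
\begin{enumerate}
\item There are positive rational numbers $c_X,r_X$ such that
\begin{equation}\label{eq NW}
\int_X\exp(\alpha)\rt=\frac{c_X}{n!}\Bigl(r_X+\frac{q(\alpha)}2\Bigr)^n\qquad(\alpha\in V_\C).
\end{equation}
\item The Lefschetz operators $L_\alpha$ and their duals $\Lambda_\alpha$, for $\alpha\in V$ with $q(\alpha)\neq0$, generate a Lie algebra $\fg\cong\so(\widetilde V)$ acting on $H^*(X,\Q)$. On $\widetilde V$ one has
\[
L_\alpha e_-=\alpha,\qquad L_\alpha\alpha'=q(\alpha,\alpha')e_+,\qquad L_\alpha e_+=0.
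\]
The element $h\in\fg$ acting by $k-2n$ on $H^k$ acts by $\pm2$ on $e_\pm$ and by $0$ on $V$. The subalgebra $\so(V)$ acts on $H^*(X,\Q)$ by derivations, and $\so(V_\C)$ contains the operator $W$ acting by $i-j$ on $H^{i,j}$. On even cohomology the pairing
\[
\langle a,b\rangle=(-1)^k\int_Xab\qquad(a\in H^{2k})
\]
is $\fg$-invariant.
\item If $X$ is projective and $E$ is a coherent sheaf, there is an algebra homomorphism $HT^*(X)\to\Ext^*(E,E)$ whose kernel annihilates $\ch(E)\rt$.
\end{enumerate}
\end{Prop}

\begin{proof}
Part (1) is the formula of Nieper-Wi\ss kirchen~\cite{NW}, extending~\cite{HS}. Part (2) is due to Looijenga--Lunts~\cite{LL} and Verbitsky~\cite{Ver}; for the statement over $\Q$ see \cite{GKLR,Tae}.

For (3), the Hochschild--Kostant--Rosenberg maps, corrected by $\rt$, identify the algebra $HH^*(X)$ and its module $HH_*(X)$ with $HT^*(X)$ and $H^*(X,\C)$. This is the theorem of Calaque, Rossi and Van den Bergh~\cite{CRV}, building on work of Kontsevich. The Hochschild class of $E$ corresponds to $\ch(E)\rt$ by~\cite{Cal}. The product of this class with $\xi\in HH^*(X)$ depends only on the image of $\xi$ in $\Ext^*(E,E)$; see~\cite{Huang}.
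\end{proof}

The action of $\fg_\C$ integrates to an action of $G=\Spin(\widetilde V_\C)$. Its subgroup $G_0=\Spin(V_\C)$ acts by graded algebra automorphisms.

\section{Proof of Theorem \ref{thm main}}\label{sec proof}

We will define $\rho$ by a formula involving only the cup product, the orientation, $q$ and the Chern classes, and show that it is $\so(V)$-equivariant. Such a map commutes with parallel transport. It is a morphism of Hodge structures on every deformation, because $W\in\so(V_\C)$. We may therefore assume that $X$ is projective.

\begin{Lem}\label{lem cyclic}
The classes $\bar\sigma^k\rt$, $0\leq k\leq n$, form a basis of $HT^*(X)\ct\rt$.
\end{Lem}

\begin{proof}
By Proposition~\ref{prop known}(3) with $E=\sO_X$, this space has dimension at most $\dim H^*(X,\sO_X)=n+1$. It contains the listed classes, since $H^*(X,\sO_X)\subset HT^*(X)$ acts by cup product. They are linearly independent, because their components in $H^*(X,\sO_X)$ are $1,\bar\sigma,\dots,\bar\sigma^n$.
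\end{proof}

Consider three endomorphisms of the bundle $\bigoplus_i\Omega^i_X$: the wedge product $L_\sigma$, the operator acting by $i-n$ on $\Omega_X^i$, and the suitably normalised contraction $\Lambda'$ with the Poisson bivector $\sigma^{-1}$. They form an $\mathfrak{sl}_2$-triple. Let
\[
w=\exp(L_\sigma)\exp(-\Lambda')\exp(L_\sigma)
\]
be its Weyl element. It maps $\Omega_X^i$ isomorphically onto $\Omega_X^{2n-i}$. We need two properties of $w$.

For a covector $\xi$, let $\xi^\sharp$ be the vector dual to it under $\sigma$. The operators $\xi\wedge(-)$ and $\xi^\sharp\ct(-)$ span a standard representation under the adjoint action of the triple, so $w$ conjugates the first into the second, up to sign. Taking products and passing to cohomology, we obtain:
\begin{enumerate}
\item[(a)] $w$ conjugates cup product with $a\in H^j(X,\Omega^i_X)$ into contraction with $\pm a^\sharp\in H^j(X,\bigwedge^iT_X)$. It commutes with cup product by $\bar\sigma$.
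\end{enumerate}

On cohomology, the first two members of the triple are the elements $L_\sigma$ and $(h+W)/2$ of $\fg_\C$. They extend to an $\mathfrak{sl}_2$-triple in $\so(\widetilde V_\C)$, for which $\C e_-\oplus\C\sigma$ and $\C\bar\sigma\oplus\C e_+$ are standard representations and $H^{1,1}$ is trivial. The third member of a triple is determined by the other two, so $\Lambda'\in\fg_\C$. Hence:
\begin{enumerate}
\item[(b)] $w$ acts as an element of $G$ that exchanges $\C\sigma\oplus\C\bar\sigma$ and $\C e_-\oplus\C e_+$.
\end{enumerate}

Put $\lambda_0=w^{-1}(\rt)$. The components of $\rt$ have types $(2j,2j)$, so
\[
\lambda_0\in\bigoplus_{j=0}^nH^{2n-2j,\,2j}(X)\subset H^{2n}(X,\C).
\]
The components of types $(2n,0)$ and $(0,2n)$ are non-zero. Indeed, they correspond to the constant term of $\rt$ and to its top term, which is non-zero by~\eqref{eq NW}.

\begin{Lem}\label{lem one}
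There is a surjective graded homomorphism $\varphi\colon H^*(X,\C)\to\C[u]/(u^{n+1})$ whose kernel is the annihilator of $\lambda_0$. On $V_\C$ it is given by $\varphi(\alpha)=q(\alpha,\beta_0)u$, where $\beta_0=\sigma+\kappa\bar\sigma$ and $\kappa\neq0$.
\end{Lem}

\begin{proof}
By Lemma~\ref{lem cyclic} and (a), the ideal generated by $\lambda_0$ has the basis $\bar\sigma^k\lambda_0$, $0\le k\le n$. As $\lambda_0$ is homogeneous, the quotient of $H^*(X,\C)$ by its annihilator is the graded algebra $\C[u]/(u^{n+1})$, with $u$ the image of $\bar\sigma$. This defines $\varphi$.

For $\alpha\in H^{1,1}$, every component of $\alpha\lambda_0$ has both Hodge degrees odd, while those of $\bar\sigma\lambda_0$ have both degrees even. Thus $\varphi(\alpha)=0$. Finally, the component of $\sigma\lambda_0$ of type $(2,2n)$ is a non-zero multiple of $\sigma\bar\sigma^n\neq0$. Hence $\varphi(\sigma)=\kappa u$ with $\kappa\ne0$.
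\end{proof}

Next we move $\lambda_0$ over the affine quadrics
\[
Q=\{v\in\widetilde V_\C: q(v)=-2r_X\},\qquad Q_0=Q\cap V_\C .
\]

\begin{Lem}\label{lem orbit}
There is a $G$-equivariant morphism $\lambda\colon Q\to H^*(X,\C)$ with $\lambda(e_-+r_Xe_+)=\rt$. We have $\lambda_0=\lambda(\beta_1)$ for a multiple $\beta_1\in Q_0$ of $\beta_0$. For $\beta\in Q_0$, the class $\lambda(\beta)$ is the component of $\exp(\beta)\rt$ in degree $2n$, and
\begin{equation}\label{eq degree}
\int_X\alpha^n\lambda(\beta)=c_X\,q(\alpha,\beta)^n\qquad(\alpha\in V_\C).
\end{equation}
\end{Lem}

\begin{proof}
Note that $q(\beta_0)=2\kappa\neq0$. Let $\alpha\in V_\C$ be non-isotropic and orthogonal to $\beta_0$. Then $L_\alpha\lambda_0=0$ by Lemma~\ref{lem one}. Since $h\lambda_0=0$, also $\Lambda_\alpha\lambda_0=0$. These operators generate the stabiliser of $\beta_0$ in $\fg_\C$. The stabiliser in $G$ is a spin group, hence connected, so it fixes $\lambda_0$.

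By (b), the vector $w\beta_0$ is a multiple of $e_-+re_+$ for some $r\in\C^*$. The stabiliser of this vector fixes $w\lambda_0=\rt$. As $G$ is transitive on $\{q=-2r\}$, we obtain an equivariant morphism $\lambda$ on this quadric with $\lambda(e_-+re_+)=\rt$. It satisfies $\lambda_0=\lambda(\beta_1)$ for $\beta_1=w^{-1}(e_-+re_+)$.

Let $\beta\in V_\C$ have square $-2r$. Then $\exp(L_\beta)(e_-+re_+)=e_-+\beta$, so $\lambda(e_-+\beta)=\exp(\beta)\rt$. Applying the one-parameter group generated by $h$ gives
\[
\lambda(t^{-2}e_-+\beta)=\sum_kt^{k-2n}\bigl[\exp(\beta)\rt\bigr]_k ,
\]
where $[\,\cdot\,]_k$ denotes the component in $H^k$. The left side tends to $\lambda(\beta)$ as $t\to\infty$. So the components of degree greater than $2n$ vanish, and the one of degree $2n$ is $\lambda(\beta)$. In particular $\int_X\exp(\beta)\rt=0$, and \eqref{eq NW} shows that $r=r_X$.

Lastly, \eqref{eq NW} gives
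\[
\int_X\exp(t\alpha)\exp(\beta)\rt=\frac{c_X}{n!}\Bigl(t\,q(\alpha,\beta)+\frac{t^2}2q(\alpha)\Bigr)^n .
\]
Comparing coefficients of $t^n$ yields~\eqref{eq degree}.
\end{proof}

The group $G_0$ is transitive on $Q_0$ and acts on cohomology by algebra automorphisms. We rescale $u$ in Lemma~\ref{lem one} and translate by $G_0$. For each $\beta\in Q_0$ this gives a graded homomorphism
\[
\varphi_\beta\colon H^*(X,\C)\to\C[u]/(u^{n+1})
\]
whose kernel is the annihilator of $\lambda(\beta)$ and which sends $\alpha\in V_\C$ to $q(\alpha,\beta)u$. These two properties determine $\varphi_\beta$, so $\varphi_{g\beta}(ga)=\varphi_\beta(a)$ for $g\in G_0$. Moreover,
\begin{equation}\label{eq trace}
\int_Xa\,\lambda(\beta)=c_X\int_{\P^n}\varphi_\beta(a).
\end{equation}
Indeed, both sides vanish outside degree $2n$. In degree $2n$ both vanish on the hyperplane $\ker\varphi_\beta$, and by~\eqref{eq degree} they take the same non-zero value on $\beta^n$.

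For $a\in H^{2k}(X,\Q)$ with $k\leq n$, write $\varphi_\beta(a)=R_a(\beta)u^k$. Applying \eqref{eq trace} to $a\beta^{n-k}$, we find
\begin{equation}\label{eq formula}
R_a(\beta)=\frac1{c_X(-2r_X)^{n-k}}\sum_{0\le j\le n/2}\frac1{(n-2j)!}\int_Xa\,\beta^{2n-k-2j}\bigl[\rt\bigr]_{4j}.
\end{equation}
The right side appears to have degree $2n-k$ in $\beta$. The next lemma reduces this degree to $k$ on the quadric.

\begin{Lem}\label{lem poly}
There is a unique $\rho(a)\in\Sym^kV$ whose restriction to $Q_0$ is $R_a$.
\end{Lem}

\begin{proof}
Let $\mathcal H_l\subset\Sym^lV$ be the space of harmonic polynomials. Since $b_2(X)\geq3$, these are pairwise non-isomorphic, absolutely irreducible representations of $\so(V)$. Restriction identifies $\bigoplus_l\mathcal H_l$ with the coordinate ring of $Q_0$ over $\Q$. It maps $\Sym^kV$ isomorphically onto the sum of those $\mathcal H_l$ with $l\le k$ and $l\equiv k\pmod 2$.

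By~\eqref{eq formula}, the function $R_a$ is defined over $\Q$ and satisfies $R_a(-\beta)=(-1)^kR_a(\beta)$. So it has components only in the $\mathcal H_l$ with $l\equiv k\pmod2$. The map $a\mapsto R_a$ is $\so(V)$-equivariant. If its component in $\mathcal H_l$ is non-zero, then $\mathcal H_l$ is a quotient of $H^{2k}(X,\Q)$. The operator $W$ has eigenvalue $2l$ on $\sigma^l\in\mathcal H_l\otimes\C$, and its eigenvalues on $H^{2k}(X,\C)$ are at most $2k$. Hence $l\leq k$.
\end{proof}

Set $\rho=0$ in odd degrees and in degrees greater than $2n$. Then $\rho_\beta=\varphi_\beta$ for all $\beta\in Q_0$. Each $\varphi_\beta$ is a ring homomorphism, and a homogeneous polynomial is determined by its restriction to $Q_0$. It follows that $\rho$ is a ring homomorphism and is the identity on $V$. It is $\so(V)$-equivariant, and \eqref{eq formula} is a formula of the kind announced at the beginning of the section. This proves Theorem~\ref{thm main}.\qed

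\section{Proofs of Theorem \ref{thm RR} and Corollary \ref{cor top}}

\begin{proof}[Proof of Theorem \ref{thm RR}]
The assertions are invariant under deformation, so we may use the results of Section~\ref{sec proof}. Formula~\eqref{eq class} is~\eqref{eq trace}.

The function $\langle\lambda(v),\lambda(v')\rangle$ on $Q\times Q$ is regular and $G$-invariant. By the first fundamental theorem of invariant theory, it equals $P(-q(v,v'))$ for some polynomial $P$. For $\alpha\in V_\C$ put
\[
v_\alpha=e_-+\alpha+\bigl(r_X+\tfrac12q(\alpha)\bigr)e_+ ,\qquad\text{so that}\qquad\lambda(v_\alpha)=\exp(\alpha)\rt .
\]
The pair $(v_0,v_\alpha)$ gives
\[
\RR_X(q(\alpha))=\int_X\exp(\alpha)\operatorname{td}_X=P\bigl(\tfrac12q(\alpha)+2r_X\bigr).
\]
The pair $(\beta,v_\alpha)$, together with \eqref{eq class} and the multiplicativity of $\rho_\beta$, gives
\[
P(-q(\alpha,\beta))=(-1)^nc_X\int_{\P^n}\exp\bigl(q(\alpha,\beta)u\bigr)\rho_\beta\bigl(\rt\bigr).
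\]
As $\rho_\beta(\rt)$ is even in $u$, we obtain
\[
P(y)=c_X\int_{\P^n}\exp(yu)\,\rho_\beta\bigl(\rt\bigr),
\]
and \eqref{eq RR} follows.

The polynomial $P$ has leading coefficient $c_X/n!$, its roots have sum zero, and its coefficients determine $\rho_\beta(\rt)$. Riemann--Roch on $\P^n$, after rescaling $u$, reads
\[
\int_{\P^n}\exp(yu)\Bigl(\frac{\delta u/2}{\sinh(\delta u/2)}\Bigr)^{n+1}
=\frac1{n!}\prod_{j=0}^{n-1}\Bigl(y+\delta\bigl(j-\tfrac{n-1}2\bigr)\Bigr).
\]
Hence the roots of $\RR_X$ form a progression with difference $2\delta$ exactly when
\[
\rho_\beta\bigl(\rt\bigr)=\Bigl(\frac{\delta u/2}{\sinh(\delta u/2)}\Bigr)^{n+1}.
\]
The right side is the square root of the Todd class attached to the total Chern class $(1-\delta^2u^2)^{n+1}$. An even total Chern class is determined by the square root of its Todd class, because the Bernoulli numbers $B_{2j}$ are non-zero. Since $\rho_\beta$ is a ring homomorphism, the last assertion follows.
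\end{proof}

\begin{Rem}
For a generalised Kummer fourfold one has $c_X=3$, $r_X=3/4$, $\int_Xc_2\alpha^2=54\,q(\alpha)$ and $\int_Xc_2^2=756$. Here $\lambda(\beta)=\beta^2/2+c_2/24$, so \eqref{eq class} gives
\[
\rho_\beta(c_2)=\tfrac13\bigl(-\tfrac{81}2+\tfrac{63}2\bigr)u^2=-3u^2 .
\]
Formula~\eqref{eq RR} then returns the known polynomial $\RR_X(x)=3\binom{x/2+2}{2}$.
\end{Rem}

\begin{proof}[Proof of Corollary \ref{cor top}]
Choose a basis of the free group $H^2(X,\Z)$, and let $K$ be the $2n$-skeleton of $(\P^\infty)^{b_2(X)}$ with its product cell structure. Then $H^*(K,\Q)$ is the algebra $S=\Sym^*V/\Sym^{>n}V$.

Let $A(K)$ be the algebra of rational polynomial forms on a triangulation of $K$. It vanishes above degree $2n$. Choosing closed representatives for the basis of $V$ therefore gives a quasi-isomorphism $S\to A(K)$. Since $X$ is formal over $\Q$ by \cite{DGMS,Sul}, its minimal model $M$ has a morphism to $H^*(X,\Q)$ inducing the identity on cohomology. By~\cite{Sul}, the composition
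\[
M\longrightarrow H^*(X,\Q)\overset{\rho}{\longrightarrow}S\longrightarrow A(K)
\]
defines a map $g\colon K\to X_\Q$ to the rationalisation of $X$, with $g^*=\rho$.

The homotopy fibre of $X\to X_\Q$ has torsion homotopy groups. The successive obstructions to lifting $g$ to $X$ thus lie in groups $H^{2j}(K,T_j)$ with $1\le j\le n$ and $T_j$ torsion. Raising all homogeneous coordinates to the $d$-th power defines a self-map $p_d$ of $K$, which multiplies such a group by $d^j$. We can therefore kill each obstruction in turn by precomposing with a suitable $p_d$. After finitely many steps we obtain $m>0$ and a lift $g'\colon K\to X$ of $g\circ p_m$. It induces multiplication by $m$ on $H^2$.

Now let $Y$ and $\psi$ be as in (1). The homomorphism $\psi$ is induced by a map $Y\to(\P^\infty)^{b_2(X)}$. By cellular approximation this map factors through $K$ up to homotopy, as there are no cells of odd dimension. Composing with $g'$ proves~(1).

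The existence statement in (2) is a special case of (1). If $k>n$ and $s\colon\P^k\to X$ is continuous, then $(s^*\alpha)^{n+1}=0$, and hence $s^*\alpha=0$, for every isotropic $\alpha\in V_\C$. These classes span $V_\C$, which proves~(2).

For (3), the class $f^*u$ is non-zero. Choose $\psi\colon H^2(X,\Z)\to\Z u$ such that $\psi(f^*u)$ is a positive multiple of $u$, and apply (1) with $Y=\P^n$. The resulting self-map $f\circ s$ of $\P^n$ has positive degree, so it is a rational homotopy equivalence.
\end{proof}

\end{document}
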